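# Sharp asymptotics for the Prague dimension and the clique cover and partition numbers of random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p\in(0,1)$ we determine the asymptotic values of the Prague dimension and the edge clique cover number of $G(n,p)$. We also determine the clique partition number for $p\le e/(1+e)$. Previously only the orders of magnitude were known. In particular, almost every graph on $n$ vertices has Prague dimension $(\frac12+o(1))n/\log_2 n$.

## 1. Introduction

A *clique cover* of $G$ is a family of cliques of $G$ covering all its edges. We consider five parameters.

- $\mathrm{cc}(G)$ is the least size of a clique cover.
- $\mathrm{cp}(G)$ is the least size of a cover by edge-disjoint cliques.
- $\mathrm{cc}_\Delta(G)$ is the least $t$ such that some cover uses every vertex at most $t$ times.
- $\mathrm{cc}'(G)$ is the least number of colours in a *properly coloured* cover, meaning that cliques of the same colour are vertex-disjoint.
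- The *Prague dimension* $\dim_P(G)$ is the least number of complete graphs whose direct product contains $G$ as an induced subgraph.

Clearly $\mathrm{cc}_\Delta\le\mathrm{cc}'$. Nešetřil and Rödl showed that $\mathrm{cc}'(\overline G)\le\dim_P(G)\le\mathrm{cc}'(\overline G)+1$ (see [7]).

Throughout, $p$ is fixed, logarithms are natural unless indicated, and $h(x)=-x\log x-(1-x)\log(1-x)$. "Whp" means with probability tending to 1.

**Previous results.** Bollobás, Erdős, Spencer and West [3] proved that whp $\mathrm{cc}(G(n,\frac12))\ge(\frac14-o(1))n^2/\log_2^2n$. Frieze and Reed [5] showed that $\mathrm{cc}(G(n,p))=\Theta(n^2/\log^2n)$. Füredi and Kantor [6] showed that $\mathrm{cc}_\Delta=\Theta(n/\log n)$ and conjectured the same for $\mathrm{cc}'$ and $\dim_P$. Guo, Patton and Warnke [7] proved their conjecture, showed that $\mathrm{cp}=\Theta(n^2/\log^2n)$, and raised the problem of finding the asymptotics of these parameters for constant $p$. Later work [8, 15] determines orders of magnitude for sparse random graphs.

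**Theorem 1.** For fixed $p\in(0,1)$ and $G\sim G(n,p)$, whp each of $\dim_P(G)$, $\mathrm{cc}'(G)$ and $\mathrm{cc}_\Delta(G)$ equals
$$\Big(\frac{h(p)}2+o(1)\Big)\frac n{\log n},$$
and
$$\mathrm{cc}(G)=(c(p)+o(1))\frac{n^2}{\log^2n},\qquad c(p)=\max_{p\le P\le1}P\,h(p/P)\log(1/P).$$

**Theorem 2.** For fixed $p\in(0,1)$, whp
$$\mathrm{cp}(G(n,p))\le\Big(\frac p4\big(1+\log\tfrac1p\big)^2+o(1)\Big)\frac{n^2}{\log^2n},$$
with equality if $p\le e/(1+e)=0.731\ldots$

Thus for almost all graphs, $\mathrm{cc}$ and $\mathrm{cp}$ are asymptotic to $0.316\ldots$ and $0.745\ldots$ times $n^2/\log_2^2n$, respectively. The lower bound for $\mathrm{cc}_\Delta$, and hence for $\mathrm{cc}'$ and $\dim_P$, is the standard counting bound. The other bounds are new. We do not prove a matching lower bound for $\mathrm{cp}$ when $p>e/(1+e)$.

The upper bounds in Theorem 1 follow from one statement. For $P\in(p,1]$ put
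$$z=-\log(1-p/P),\qquad\lambda=Pz,\qquad D=\log(1/P)+h(p/P)/z .$$

**Theorem 3.** For fixed $0<p<P\le1$, whp $G(n,p)$ has a properly coloured clique cover with at most $(\lambda D^2/4+o(1))n^2/\log^2n$ cliques and at most $(\lambda D/2+o(1))n/\log n$ colours.

For $P=1$ we have $\lambda D=h(p)=h(1-p)$. This gives the upper bounds for $\mathrm{cc}'$, $\mathrm{cc}_\Delta$ and $\dim_P$. By the intermediate value theorem, some $P\in(p,1)$ satisfies $z\log(1/P)=h(p/P)$. For this $P$,
$$\lambda D^2/4=P\,h(p/P)\log(1/P)\le c(p),$$
which gives the upper bound for $\mathrm{cc}$.

**Method.** Our covering step resembles a construction of Basu, Rödl and Sales [2], developed for $k$-representations. They take *quasicliques*, vertex sets that are atypically dense at every vertex. They show that these are spread evenly over the pairs, sample them independently, and repair the result. Our quasicliques, whose per-vertex condition is modelled on theirs, are cliques of $G$ sampled with a bias towards edges that are still uncovered.

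A covering process must normally use smaller cliques as uncovered edges become scarce. We avoid this by arranging that every clique meets edges at all stages of the process in equal proportions. Its size is then governed by the average difficulty of the stages. This is the principle of *spatial coupling* from coding theory [11] and group testing [4]. We implement it with cyclotomic classes, in the spirit of Wilson [17].

**Quoted results.** Besides standard concentration inequalities and the prime number theorem in progressions, we use the following.

- **(A) Weil's bound** [12, Theorem 5.41]. Let $\chi$ be a multiplicative character of order $L>1$ of a field of order $M$. If $g$ is a monic polynomial with $r\ge1$ distinct roots and is not an $L$th power, then $|\sum_x\chi(g(x))|\le(r-1)\sqrt M$.
- **(B) Marton's inequality** [14]. A probability measure $\nu$ and a product measure $\mu$ on $\{0,1\}^N$ have a coupling with expected Hamming distance at most $\sqrt{N\,\mathrm{KL}(\nu\|\mu)/2}\le\sqrt{N\chi^2(\nu\|\mu)/2}$.
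- **(C)** [7]. There is an absolute constant $C$ such that, for fixed $\varepsilon\le\frac12$, whp $\mathrm{cp}(G(n,\varepsilon))\le C\varepsilon\log^2(1/\varepsilon)\,n^2/\log^2n$.
- **(D)** (See [10].) Whp, $e(X,Y)=p|X||Y|+O(\sqrt{n|X||Y|})$ for all vertex sets $X,Y$ of $G(n,p)$. Here $e(X,Y)$ counts ordered adjacent pairs.

## 2. Lower bounds in Theorem 1

A graph with $(p+o(1))\binom n2$ edges has probability $\exp(-(h(p)+o(1))n^2/2)$. A cover using each vertex at most $t$ times can be written as a list of at most $tn$ vertices, with the last vertex of each clique marked. So at most $2(2n)^{tn}$ graphs have $\mathrm{cc}_\Delta\le t$. This proves the lower bounds for $\mathrm{cc}_\Delta$, $\mathrm{cc}'$ and $\dim_P$.

For $\mathrm{cc}$, fix $P\in(p,1)$. Generate $G'\sim G(n,P)$, and obtain $G$ by keeping each edge with probability $p/P$. By Markov's inequality, whp the number $X$ of cliques of $G'$ satisfies
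$$X\le n\sum_{k\le n}n^kP^{\binom k2}\le\exp\Big((1+o(1))\frac{\log^2n}{2\log(1/P)}\Big).$$
Given $G'$, at most $(X+1)^T$ of its subgraphs have $\mathrm{cc}\le T$. Whp the conditional probability of the outcome $G$ is $\exp(-(P\,h(p/P)+o(1))n^2/2)$. Hence whp
$$\mathrm{cc}(G)\ge\big(P\,h(p/P)\log(1/P)-o(1)\big)n^2/\log^2n.$$
Maximising over $P$ gives the claim.

## 3. The schedule

Let $q$ be prime, $k=q^2$, and let $\mathbb F$ be the field of order $M=q^d$. Suppose that
$$w\mid q+1,\qquad 2\le w\le L,\qquad L\mid\frac{q^d-1}{q-1},\qquad\sqrt M>qL^q.\tag{1}$$

**Lemma 4.** The pairs of $\mathbb F$ can be split into equally large *layers* $0,\dots,L-1$ so that the following holds. For each *stage* $t=0,\dots,L-w$ there is a family of $k$-subsets of $\mathbb F$, called *templates*, such that:

1. the family is a union of partitions of $\mathbb F$;
2. each pair in layers $t,\dots,t+w-1$ lies in exactly $(q+1)/w$ templates, and other pairs lie in none;
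3. within a template, each point lies in exactly $(k-1)/w$ pairs of each of these layers.

*Proof.* Let $\operatorname{ind}:\mathbb F^*\to\mathbb Z/L$ be a discrete logarithm reduced modulo $L$. By (1) it vanishes on $\mathbb F_q^*$. Put $\{x,y\}$ in layer $\operatorname{ind}(x-y)$.

For any prescribed values $(i_a)_{a\in\mathbb F_q}$ there is $\theta\notin\mathbb F_q$ with $\operatorname{ind}(\theta+a)=i_a$ for all $a$. To see this, expand the indicators of these conditions in characters and sum over $\theta\notin\mathbb F_q$. By (A), $L^q$ times the number of solutions is at least $M-q-(L^q-1)q\sqrt M>0$.

The space $U=\mathbb F_q+\theta\mathbb F_q$ has $q+1$ directions, represented by $1$ and the elements $\theta+a$. Choose $\theta$ so that each of $0,\dots,w-1$ is the index of exactly $(q+1)/w$ directions. At stage $t$, take all additive cosets of $gU$ for each $g\in\mathbb F^*/\mathbb F_q^*$ with $\operatorname{ind}g=t$, counting repetitions.

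Properties 1 and 3 are immediate. Property 2 holds because $x-y\in gU$ exactly when $g=(x-y)/u$ modulo $\mathbb F_q^*$ for a direction $u$ of $U$. ∎

A pair of layer $\tau\in[t,t+w-1]$ is *active* at stage $t$, and its *age* is then $t-\tau+w\in\{1,\dots,w\}$. Layers with $w-1\le\tau\le L-w$ are *interior*. They pass through all the ages $1,\dots,w$ in order.

## 4. Covering almost all edges

Fix $p$ and $P$. Constants in $O(\varepsilon)$ depend only on $p$ and $P$. Other implicit constants may also depend on $\varepsilon$.

**Proposition 5.** For small $\varepsilon>0$ and large $n$, there is a randomised rule assigning to $G\sim G(n,p)$ a properly coloured family of its cliques, of size $O(\log n)$, such that:

- there are at most $(\lambda D^2/4+O(\varepsilon))n^2/\log^2n$ cliques;
- there are at most $(\lambda D/2+O(\varepsilon))n/\log n$ colours;
- the expected number of uncovered edges is $O(\varepsilon)n^2$.

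### 4.1 Rates

Each vertex pair will be a *non-edge*, *open* or *closed*. A *hit* turns an open pair into a closed one.

For small $\eta>0$ and large $w$, put $s_j=\eta+j(z-2\eta)/w$ and $\delta=P(z-2\eta)/w$. Let $\mu_j$ give the three states the probabilities
$$1-p,\qquad P(e^{-s_j}-e^{-z}),\qquad P(1-e^{-s_j}).$$
For $1\le j\le w$, define weights by
$$f_j(\text{non-edge})=0,\qquad f_j(\text{open})=\frac1\delta\log\frac{\mu_{j-1}(\text{open})}{\mu_j(\text{open})},\qquad\mathbb E_{\mu_{j-1}}f_j=1 .$$
If a pair with state $X\sim\mu_{j-1}$ receives $\mathrm{Poisson}(\delta f_j(X))$ hits, its new state has law $\mu_j$.

As $w\to\infty$ with $\eta$ fixed, uniformly in $j$, we have $\mu_{j-1}(\text{open})f_j(\text{open})=e^{-s_j}+o(1)$ and $f_j(\text{closed})=1/P+o(1)>0$. Hence
$$D_j:=\mathbb E_{\mu_{j-1}}[f_j\log f_j]=\log\frac1P+e^{-s_j}\log\frac{e^{-s_j}}{e^{-s_j}-e^{-z}}+o(1).$$
Moreover,
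$$\int_0^ze^{-s}\log\frac{e^{-s}}{e^{-s}-e^{-z}}\,ds=h(e^{-z})=h(p/P).$$
Write $\bar D=\frac1w\sum_jD_j$. We can therefore fix $\eta$, and then $w$, so that
$$|w\delta-\lambda|\le\varepsilon,\qquad|\bar D-D|\le\varepsilon,\qquad\mu_0(\text{closed})+\mu_w(\text{open})\le\varepsilon.\tag{2}$$

Fix an integer $L\ge\max(w/\varepsilon,\varepsilon^{-2})$. Choose a prime $q\equiv-1\pmod w$ with
$$k=q^2=(1+o(1))\frac{2(1-2\varepsilon)\log n}{\bar D+\varepsilon}.$$
The map $x\mapsto1+qx$ permutes $\mathbb Z/L$, so some $d\in[q,q+L]$ satisfies $L\mid1+q+\dots+q^{d-1}$. Then (1) holds. Also $M=q^d$ is $n^{o(1)}$ and exceeds every fixed power of $\log n$.

### 4.2 Cells, links and blocks

Put $m=\lfloor n/M^2\rfloor$, so that
$$(k-1)(\bar D+\varepsilon)\le2(1-\varepsilon)\log m.\tag{3}$$
Split all but fewer than $M^2$ vertices into *vertex cells* of size $m$, indexed by $\mathbb F\times[M]$. Take $R=(1+2\varepsilon+o(1))w\delta n/k$ colours, with $m\mid R$, and split them into *colour cells* of size $m$. There are at least $M$ colour cells.

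A *vertex link* is a pair of vertex cells with distinct first coordinates. It inherits its layer and age from these coordinates. A *colour link* consists of a colour cell and a vertex cell, and is active at every stage. The $m^2$ pairs between the two cells of a link are its *entries*.

A *block* of stage $t$ consists of one vertex cell above each point of a stage-$t$ template, together with one colour cell. In each stage choose a Poisson number of independent uniform blocks, so that every active vertex link lies in $\Lambda=\log^4n$ blocks on average.

Each colour link then lies in the same expected number $\Lambda_0$ of blocks of the stage. There are $A=\frac wL\binom M2M^2$ active vertex links, and double counting gives $\Lambda A/\binom k2=\Lambda_0(R/m)M^2/k$. Therefore
$$\delta_0:=\frac{\delta\Lambda_0}{\Lambda}=\frac{1+o(1)}{(1+2\varepsilon)L}\le\frac{1-\varepsilon}L.\tag{4}$$

Consider the bipartite incidence graph between the links and the chosen blocks of all stages. Call a block *good* if its ball of radius $2L+1$ in this graph is a tree. Put $\gamma=1/\log n$.

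**Lemma 6.** Whp the following hold in every stage. Each active link lies in at most $1+\gamma$ times its expected number of blocks, and there are $(1+o(1))\Lambda A/\binom k2$ good blocks.

*Proof.* Poisson tail bounds give the degree bound and the total number of blocks. By Markov's inequality it remains to show that a given chosen block is good with probability $1-o(1)$.

Conditional on its presence, the other blocks form the original Poisson process. Explore the ball breadth first, revealing at each step all unrevealed blocks through one link. By the degree bound, whp only $(\log n)^{O(1)}$ steps and cells occur.

The expected number of blocks through a link is $O(\Lambda)$, and through three given cells it is $O(\Lambda/M)$. Suppose $s$ cells have been seen. The probability that the next step reveals a block containing a third seen cell, or two blocks sharing a third cell, is $O((s\Lambda+k\Lambda^2)/M)$. So whp every revealed block brings $k-1$ new cells, and the ball is a tree. ∎

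Fix such a system of blocks, independently of $G$.

Colour entries will also be open or closed. Define $\phi_0=1$ and $\phi_{t+1}=\phi_te^{-\delta_0/\phi_t}\ge\phi_t-\delta_0$. By (4), $\phi_t\ge\varepsilon$ for $t\le L$. At stage $t$ give each active link $\ell$ a law $\mu_\ell$, a weight $f_\ell$ and a load $\delta_\ell$:

- A vertex link of age $j$ has $\mu_{j-1}$, $f_j$ and $\delta$.
- A colour link has $\mu_\ell(\text{open})=\phi_t$, $f_\ell(\text{open})=1/\phi_t$, $f_\ell(\text{closed})=0$ and load $\delta_0$.

In both cases $f_\ell$ is bounded and has mean 1 under $\mu_\ell$. For an entry $e$ of $\ell$, write $f_e$ for the value of $f_\ell$ at the current state of $e$.

### 4.3 Quasicliques are evenly spread

Fix a block. A *tuple* $x$ picks one element from each of its $k+1$ cells. Call $x$ a *quasiclique* if $f_e>0$ for all its entries, and each of its $k$ vertices $v$ satisfies
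$$\sum_{u\ne v}\log f_{uv}\le(k-1)(\bar D+\varepsilon).\tag{5}$$
The sum is over the other vertices of $x$. In particular, the vertices of a quasiclique form a clique of $G$.

Put $W(x)=\prod_{e\subset x}f_e$ if $x$ is a quasiclique, and $W(x)=0$ otherwise. Let $Z_e$ be the average of $W$ over the $m^{k-1}$ tuples containing the entry $e$.

**Lemma 7.** Suppose the states of all entries of the block are independent, with the laws $\mu_\ell$. Then
$$\mathbb EW(x)\ge1-n^{-\Omega(1)}\quad\text{and}\quad\mathbb E(Z_e-f_e)^2\le n^{-\Omega(1)}.$$

*Proof.* Tilt the law by $\prod_{e\subset x}f_e$. The entries remain independent, and the terms in (5) are bounded. By Lemma 4(3), their sum has mean $(k-1)\bar D$. By Hoeffding's inequality, $x$ is a quasiclique with tilted probability $1-ke^{-\Omega(k)}$. This proves the first claim, and also gives $\mathbb E[f_eZ_e]\ge\mathbb Ef_e^2-n^{-\Omega(1)}$.

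It remains to show that $\mathbb EZ_e^2\le\mathbb Ef_e^2+n^{-\Omega(1)}$. Take independent uniform tuples $x,x'$ containing $e$. Let $I$ be their set of common vertices, and put $i=|I|$.

If the tuples agree only in $e$, then $\mathbb E[W(x)W(x')]\le\mathbb Ef_e^2$. They agree somewhere else with probability at most $k/m$. If $i\le4/\varepsilon$, the expectation is $O(1)$, so these cases contribute $O(k/m)$.

For larger $i$, let $a$, $b$, $c$ be the products of the weights of the vertex pairs of $x$ having two, one and no endpoints in $I$, respectively. Summing (5) over $I$ and using (3) gives $a^2b\le m^{2(1-\varepsilon)i}$ whenever $x$ is a quasiclique. In that case
$$abc\le m^{(1-\varepsilon)i}\sqrt b\,c .$$
The entries in $b$ and $c$ do not occur in $x'$, and $\mathbb E[\sqrt b\,c]\le1$. At most $i$ colour entries are shared, each of weight at most $1/\varepsilon$. Hence $\mathbb E[W(x)W(x')]\le(m^{1-\varepsilon}/\varepsilon)^i$.

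The probability of $i$ common vertices is at most $(k/m)^{i-2}$. So these cases contribute at most
$$m^2\sum_{i>4/\varepsilon}(km^{-\varepsilon}/\varepsilon)^i\le m^{-2+o(1)}.\qquad∎$$

Now set
$$\widetilde W(x)=W(x)\prod_{e\subset x}\min(1,f_e/Z_e),$$
with $\widetilde W(x)=0$ if $W(x)=0$. For any states, the average of $\widetilde W$ over the tuples containing $e$ is at most $f_e$. Also,
$$\operatorname{avg}_x\big(W(x)-\widetilde W(x)\big)\le\sum_\ell\operatorname{avg}_{e\in\ell}(Z_e-f_e)_+ ,$$
where the sum is over the $O(k^2)$ links of the block. Under the hypothesis of Lemma 7, therefore,
$$\mathbb E\operatorname{avg}_x\widetilde W(x)=1-o(1).\tag{6}$$

### 4.4 The process

Initially all colour entries are open. Mark the edges of $G$ open or closed independently, so that entries in layer $\tau$ have law $\mu_{\max(0,w-1-\tau)}$. Put $\beta=\delta/((1+\gamma)\Lambda)$. In each stage do the following, using the states at the start of that stage.

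1. In every block of the stage, sample each tuple $x$ independently $\mathrm{Poisson}(\beta m^{1-k}\widetilde W(x))$ times. Each sample hits all its entries.
2. By Lemma 6, an entry $e$ of an active link $\ell$ has now been hit with intensity at most $\delta_\ell f_e$. Add independent Poisson *dummy hits* to make the intensity exactly $\delta_\ell f_e$. (A similar stabilisation is used in [7].)
3. Close every open entry that was hit.

A tuple contains at most one entry of any link. So, given the past, the hit counts within one link are independent $\mathrm{Poisson}(\delta_\ell f_e)$ variables. By induction, at the start of each stage the entries of each active link $\ell$ are independent with law exactly $\mu_\ell$.

Give each link and each block its own source of randomness, with the initial states belonging to the links. The state of a link before stage $t$ depends only on sources reachable from it by incidence paths of length at most $2t$ through blocks of earlier stages. For distinct links of a good stage-$t$ block, these sets of sources are disjoint. Thus **every good block satisfies the hypothesis of Lemma 7**.

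Each sample gives a clique of $G$ and a colour. If a sample hits a colour entry $(c,v)$ that is hit more than once in that stage, delete $v$ from its clique. Closed colour entries are never hit, so the resulting family is properly coloured.

*Size.* The number of hits on an active vertex link in one stage is a sum of $m^2$ independent variables with mean $\delta$ and bounded variance. By Chebyshev's inequality, whp it is $(1+o(1))\delta m^2$ for all such links and stages. The number of samples is then at most
$$(1+o(1))\frac{LA\delta m^2}{\binom k2}=(1+o(1))\frac{w\delta n^2}{k^2}.$$
If this bound fails, output the empty family. By (2), this bound and the number $R$ of colours are as required.

*Uncovered edges.* There are four kinds.

- There are $O(w/L)n^2+o(n^2)=O(\varepsilon)n^2$ pairs outside the interior vertex links.
- By (2), in expectation at most $\varepsilon n^2$ entries of interior links start closed or finish open.
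- Some edges are closed by dummy hits. In one stage the expected total number of hits on vertex entries is $A\delta m^2$. By (6) and Lemma 6, samples from good blocks account for $(1-o(1))\Lambda A\beta m^2=(1-o(1))A\delta m^2$ of these. So the expected number of dummy hits on vertex entries is $o(n^2)$.
- Some edges are lost by deleting vertices. If $N\sim\mathrm{Poisson}(a)$, then $\mathbb E[N1_{N\ge2}]\le a^2$. So the expected number of deletions is at most $LRn\delta_0^2/\varepsilon\le Rn/(\varepsilon L)\le\varepsilon Rn$. Each loses fewer than $k$ edges, for a total of $O(\varepsilon)n^2$.

This proves Proposition 5. ∎

## 5. Completing the cover

### 5.1 From average degree to maximum degree

We show that whp the uncovered graph can be taken to have maximum degree $O(\varepsilon)n$, with the same bounds on cliques and colours.

Choose a prime $r\in[\log^3n,2\log^3n]$. By adding vertices and deleting them afterwards, we may assume $r^2\mid n$. Split the vertices into $r^2$ equal groups, indexed by the points of the affine plane of order $r$.

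For each line, take the graph induced on its $n/r$ vertices and resample the pairs inside groups. This gives independent copies of $G(n/r,p)$. Apply Proposition 5 to each, after a uniformly random relabelling. Discard every clique with two vertices in one group. The remaining cliques are cliques of $G$.

By symmetry, a given pair from different groups is an uncovered edge before discarding with probability $O(\varepsilon)$. If it is covered, choose one of its cliques uniformly. Given the size of this clique, its other vertices form a uniform subset, so it is discarded with probability $O(\log^2n/r)=o(1)$.

The uncovered degree of a vertex is therefore at most $n/r^2$ plus a sum of $r+1$ independent variables in $[0,n/r]$ with total mean $O(\varepsilon)n$. By Hoeffding's inequality, whp all these degrees are $O(\varepsilon)n$.

There are $r^2+r$ lines. Parallel lines can share colours, so only $r+1$ palettes are needed. Since $\log(n/r)\sim\log n$, both bounds of Proposition 5 are preserved.

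### 5.2 Covering an arbitrary sparse remainder

**Lemma 8.** Fix $0<\alpha_0\le\min(p,\frac12)$. Whp every subgraph $H$ of $G\sim G(n,p)$ with maximum degree at most $\alpha_0n$ can be covered by
$$O(\alpha_0\log^2(1/\alpha_0))\,n^2/\log^2n$$
cliques of $G$, properly coloured with $O(\alpha_0\log(1/\alpha_0))\,n/\log n$ colours. The implied constants are absolute.

*Proof.* **Counting small cliques.** Let $c_j(X)$ be the number of ordered $j$-cliques in $G[X]$. We claim that for $j\le0.01\log n/\log(2/p)$ and $|X|\ge n^{0.6}(2/p)^j$,
$$c_j(X)=|X|^jp^{\binom j2}\exp(\pm j^2n^{-0.02}).\tag{7}$$
By (D), all but $O(n^{-0.1}|X|)$ vertices $v\in X$ have $|N(v)\cap X|=(p\pm n^{-0.05})|X|$. Use induction on $j$ in $c_{j+1}(X)=\sum_{v\in X}c_j(N(v)\cap X)$. An exceptional vertex contributes at most $c_j(X)$, which is at most $2p^{-j}\le2n^{0.01}$ times the typical contribution. This proves (7).

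Now suppose $\Delta(H)\le\alpha n$, where $\log^{-3}n\le\alpha\le\alpha_0$. Put $s=\lfloor0.01\log n/\log(8/\alpha)\rfloor$. We use the following fact.

$(*)$ If $|Y|\ge n^{0.7}$ and every vertex of $Y$ has at least $\alpha n/4$ $H$-neighbours in $Z$, then there are $s$-cliques $A\subset Y$ and $B\subset Z$ of $G$ that are completely joined in $H$.

Indeed, at least $\alpha n/8$ vertices of $Z$ have at least $\alpha|Y|/8$ $H$-neighbours in $Y$. By (7) and averaging, some $s$-clique $A\subset Y$ has at least $(1-o(1))(\alpha n/8)(\alpha/8)^s\ge n^{0.9}$ common $H$-neighbours in $Z$. By (7), these contain an $s$-clique $B$.

**One colour class.** Give weight $2^{d_H(v)/s}$ to each vertex with $d_H(v)>\alpha n/2$, and weight zero to the others. A clique *serves* $v$ if it covers at least $s$ edges of $H$ at $v$. We find disjoint cliques, each of size greater than $s$, serving at least $1/201$ of the total weight.

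List the vertices of positive weight in decreasing order of weight. Cut the list into groups $V_0,V_1,\dots$ of sizes $2^i\lceil n^{0.8}\rceil$, the last possibly incomplete.

First serve each $v\in V_0$ by joining it to an $s$-clique in its $H$-neighbourhood. Avoid earlier choices and the first $n^{0.9}$ vertices of the list. This is possible by (7). It uses at most $n^{0.8+o(1)}$ vertices, and an $o(1)$ fraction of each complete group $V_i$ with $i\ge1$.

Next, for each complete $V_i$ with $i\ge1$ in turn, choose disjoint cliques $A\cup B$ from $(*)$, with $A\subset V_i$, until the sets $A$ cover at least $|V_i|/100$ vertices.

To see that this is possible, note that up to this point the second step has used at most $|V_i|/20$ vertices in total. Since $\Delta(H)\le\alpha n$, at most $|V_i|/4$ vertices have $\alpha n/5$ or more $H$-neighbours among them. So at least half of $V_i$ is unused and has at least $\alpha n/4$ unused $H$-neighbours, and $(*)$ applies.

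The weight served in a complete $V_i$ is at least $1/200$ of the weight of $V_{i+1}$, and all of $V_0$ is served. This gives the fraction $1/201$.

**Iteration.** Removing the covered edges at least halves the weight of each served vertex. The total weight starts at most $n2^{\alpha n/s}$, and it is at least 1 while it is positive. So after $O(\alpha n/s)$ colour classes, each with at most $n/s$ cliques, we have $\Delta(H)\le\alpha n/2$.

Apply this for $\alpha=\alpha_0,\alpha_0/2,\dots$ until $\alpha<\log^{-3}n$. Cover the remainder by single edges, coloured greedily. Summing over the values of $\alpha$ gives both bounds. ∎

Apply Lemma 8 with $\alpha_0=O(\varepsilon)$ to the remainder from §5.1. Since $\varepsilon$ is arbitrary, Theorem 3 follows, and with it Theorem 1.

## 6. Clique partitions: the upper bound

We first show that removing one suitable clique leaves a random graph almost exactly random. We identify graphs with their edge indicator vectors, and write $1_S$ for the complete graph on $S$.

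**Lemma 9.** Fix $\varepsilon>0$. Take $k=O(\log m)$ cells of size $m$ and densities $x_{ab}\in[\varepsilon,1-\varepsilon]$. Suppose that for each cell $a$,
$$\max\Big(\sum_{b\ne a}\log\frac1{x_{ab}},\ \sum_{b\ne a}\log\frac1{1-x_{ab}}\Big)\le2(1-\varepsilon)\log m.\tag{8}$$
Let $X$ and $X'$ be $k$-partite random graphs with independent edges and densities $x_{ab}$ and $x_{ab}-m^{-2}$. They can be coupled with a random transversal $S$ of the cells so that
$$\mathbb E\|X-X'-1_S\|_1\le m^{-1/2+o(1)}.$$

*Proof.* Put $\rho=m^{-2}$. Let $Y$ have independent edges with densities $y=(x-\rho)/(1-\rho)$, and let $S$ be an independent uniform transversal. Form $Y^+$ by adding all pairs of $S$ to $Y$, and $Y^-$ by deleting them.

Then $Y^+-Y^-=1_S$, and $Y^+$ and $Y^-$ have edge marginals $x$ and $x-\rho$. By (B), it suffices to show that their $\chi^2$-divergences from the laws of $X$ and $X'$, respectively, are at most $m^{-3+o(1)}$.

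Given $S$, the edges of $Y^+$ are independent with means $x+(1-y)(1_S(e)-\rho)$. Those of $Y^-$ are independent with means $x-\rho-y(1_S(e)-\rho)$. So in either case, with $S'$ an independent copy of $S$,
$$1+\chi^2=\mathbb E\prod_e\big(1+g_e(1_S(e)-\rho)(1_{S'}(e)-\rho)\big).$$
Here $g=(1-x)/x+O(\rho)$ for $Y^+$, and $g=x/(1-x)+O(\rho)$ for $Y^-$.

Consider the product over the pairs between cells $a$ and $b$. If $S$ and $S'$ use different pairs there, it equals
$$\alpha_{ab}=(1-g_{ab}\rho(1-\rho))^2(1+g_{ab}\rho^2)^{m^2-2}=1-g_{ab}\rho+O(\rho^2).$$
If they use the same pair, it equals $\alpha_{ab}A_{ab}$, where $A_{ab}=1+g_{ab}+O(\rho)\ge1$.

Let $I$ be the set of cells where $S$ and $S'$ agree. It contains each cell independently with probability $1/m$, and
$$1+\chi^2=\prod_{ab}\alpha_{ab}\cdot\mathbb E\prod_{ab\subset I}A_{ab}.$$
The product over $ab\subset I$ is $O(1)$ if $|I|\le4/\varepsilon$. By (8), it is always at most $(2m^{1-\varepsilon})^{|I|}$. So the sets with $|I|\ge3$ contribute at most $m^{-3+o(1)}$ to the expectation.

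Thus, up to errors of size at most $m^{-3+o(1)}$, the expectation is $1+\rho\sum g_{ab}$ and $\prod\alpha_{ab}$ is $1-\rho\sum g_{ab}$. The first-order terms cancel, as required. ∎

Fix a small $\varepsilon>0$ and choose a prime $q$ with
$$k=q^2=(1+o(1))\frac{2(1-2\varepsilon)\log n}{1+\log(1/p)}.$$
Apply Lemma 4 with $w=q+1$, $L=(q^{11}-1)/(q-1)$ and $d=33q$. Then (1) holds, $M=n^{o(1)}$, and $w/L=o(\log^{-4}n)$.

Since $\mathrm{cp}$ is monotone under taking induced subgraphs, we may assume $n=Mm$. Take one cell of size $m$ for each point of $\mathbb F$. Put $B=\lfloor(p-\varepsilon)m^2/w\rfloor$ and $p_j=p-jB/m^2$.

Start with a graph $X_0$ with independent edges, of density $p_{\max(0,w-1-\tau)}$ in layer $\tau$, and with no edges inside cells. Go through the stages in order. For each template, apply the transition $X\mapsto(X',S)$ of Lemma 9 to its cells $B$ times, leaving all other pairs unchanged. After every step the whole graph again has independent edges.

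An active pair of cells lies in exactly one template of the stage, so at age $j$ its density goes from $p_{j-1}$ to $p_j$. By Lemma 4(3), the two sums in (8) are $(1+o(1))k$ times the averages of $-\log x$ and $-\log(1-x)$ over $[\varepsilon,p]$. For small $\varepsilon$, both averages are at most $1+\log(1/p)$. So (8) holds at every step.

We obtain at most $wB\binom M2/\binom k2\le(1+o(1))pn^2/k^2$ sets $S_i$ and a final graph $X_*$, with
$$\mathbb E\Big\|X_0-X_*-\sum_i1_{S_i}\Big\|_1\le n^{3/2+o(1)}.$$
On interior layers, $X_0$ has density $p$ and $X_*$ has density $\varepsilon+O(w/m^2)$. So we can couple them with $G\sim G(n,p)$ and $H\sim G(n,\varepsilon)$, respectively, at expected distance $o(n^2/\log^4n)$.

Add to the sets $S_i$ a clique partition of $H$ given by (C). Let $F(e)$ be the number of sets in the resulting family that contain the pair $e$. Whp all the sets have size $O(\log n)$, and $\|F-G\|_1=o(n^2/\log^4n)$.

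Delete every set containing a pair with $F(e)\ne G(e)$. This deletes at most $2\|F-G\|_1$ sets. The remaining sets are edge-disjoint cliques of $G$, and they miss only $o(n^2/\log^2n)$ edges, which we add singly. Hence whp
$$\mathrm{cp}(G)\le\Big(\frac{p(1+\log(1/p))^2}{4(1-2\varepsilon)^2}+C\varepsilon\log^2\frac1\varepsilon+o(1)\Big)\frac{n^2}{\log^2n}.$$
Letting $\varepsilon\to0$ proves the upper bound in Theorem 2.

## 7. Clique partitions: the lower bound

We use the random-order entropy method of Radhakrishnan [16] and Linial and Luria [13]. Acan and Kahn [1] remark that it does not directly handle packings of cliques of growing size. Lemma 11 supplies the estimate we need.

Let $k_0=\Theta(\log n)$ be a whp upper bound on the clique number. Put
$$b(t)=-\log(1-pt),\qquad g(k,t)=\big(k\log n-\tfrac12k^2b(t)\big)_+ .$$

**Lemma 10.** Whp, uniformly for $k\le k_0$, $t\in[0,1]$ and vertex sets $R$ with $|R|\le k$,
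$$\sum_{K\supseteq R,\ |K|=k}(1-t)^{e(K)-e(R)}\le\exp\big(g(k,t)+o(\log^2n)\big).$$

*Proof.* Let $r=\lceil\log^3n\rceil$, and expand the $r$th moment of the sum over $K_1,\dots,K_r$. Suppose $K_i$ has $j$ vertices outside $R\cup K_1\cup\dots\cup K_{i-1}$. At least $j(k-1)/2$ of its pairs touch these vertices, and none of those pairs occurred earlier. Keep only their factors, each of mean $e^{-b(t)}$, and bound the other factors by 1. The moment is at most
$$\Big((rk+1)^k\sum_{j=0}^kn^je^{-j(k-1)b(t)/2}\Big)^r\le\exp\big(r\,(g(k,t)+o(\log^2n))\big).$$
By Markov's inequality, the sum exceeds $e$ times the $r$th root of this bound with probability at most $e^{-r}$. Take a union bound over $k$, $R$ and the multiples $t$ of $1/\lceil\log n\rceil$. Monotonicity in $t$ handles the other values. ∎

Given a clique partition of $G$, let $a(K)$ be the number of its cliques meeting $K$ in at least two vertices. Put $\sigma=k_0^{3/4}$.

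**Lemma 11.** Suppose $G$ satisfies Lemma 10 and has clique number at most $k_0$. Then for every clique partition, every $k\le k_0$ and every $t<1$,
$$\sum_{|K|=k}(1-t)^{a(K)}\le(1-t)^{-\sigma k}\exp\big(g(k,t)+o(\log^2n)\big).$$

*Proof.* Call a pair of $K$ *special* if it lies in a clique of the partition that meets $K$ in at least three vertices. Let $R(K)$ be the set of vertices of $K$ lying in at least $\sigma$ special pairs. Distinct non-special edges of $G[K]$ lie in distinct cliques, so
$$a(K)\ge e(K)-e(R(K))-\sigma k.$$
By Lemma 10, it suffices to show that $R(K)$ takes only $\exp(o(\log^2n))$ values.

We use a sampling argument familiar from locally decodable codes [9]. For $v\in R(K)$ there are at least $\sigma/3$ disjoint pairs in $K\setminus\{v\}$, each lying with $v$ in a clique of the partition. Select each vertex of $K$ independently with probability $k_0^{-1/4}$. The probability that none of these pairs is fully selected is at most $\exp(-k_0^{1/4}/3)$. Add every $v\in R(K)$ for which this happens to the selected set.

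The expected size of the resulting set is at most $2\sigma$. So there is a set $Z$ of size at most $2\sigma$ such that every vertex of $R(K)$ lies in $Z$ or in the partition clique through two vertices of $Z$. Given $Z$, there are at most $k_0^3$ such vertices. So $R(K)$ has at most $(n+1)^{2\sigma}(k_0^3+1)^{k_0}=\exp(o(\log^2n))$ possible values. ∎

Now let $p\le e/(1+e)$. Suppose that for infinitely many $n$ we have $\mathrm{cp}(G)\le\xi n^2/\log^2n$ with probability bounded away from zero.

Then at least $\exp((h(p)-o(1))n^2/2)$ graphs satisfy this bound, have $(p+o(1))\binom n2$ edges, and meet the hypotheses of Lemma 11. Choose an ordered optimal partition of each. There are only $e^{o(n^2)}$ possible size sequences, so we may restrict to one sequence $(k_1,\dots,k_T)$. It satisfies $\sum k_i^2=(p+o(1))n^2$.

Let $(C_1,\dots,C_T)$ be the partition of a uniformly chosen remaining graph. Its entropy is at least $(h(p)-o(1))n^2/2$.

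Reveal the cliques in the order of independent uniform times $t_i\in[0,1]$. Let $N_i$ be the number of $k_i$-sets sharing no pair with a clique revealed before $C_i$. By the chain rule, the entropy is at most $\sum_i\mathbb E\log N_i$. Given the partition and $t_i=t$, the mean of $N_i$ is at most $\sum_{|K|=k_i}(1-t)^{a(K)-1}$.

Apply Jensen's inequality and Lemma 11. Since $T=O(n^2/\log^2n)$ and $\log(1-t)$ is integrable,
$$(h(p)-o(1))\frac{n^2}2\le\log^2n\sum_i\Psi\Big(\frac{k_i^2}{\log^2n}\Big),\qquad\Psi(u)=\int_0^1\big(\sqrt u-\tfrac12u\,b(t)\big)_+dt.\tag{9}$$

The function $\Psi$ is concave. To check this, put $v=u^{-1/2}$ and let $t_0$ be the largest $t\le1$ with $b(t)\le2v$. Then $2\Psi'(u)=\int_0^{t_0}(v-b(t))\,dt$, which is continuous in $v$. Its derivative in $v$ is 1 when $2v>b(1)$, and is $t_0-b(t_0)/b'(t_0)$ when $2v<b(1)$. The latter is nonnegative because $b$ is convex and $b(0)=0$.

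Let $\bar u=(p+o(1))n^2/(T\log^2n)$ be the mean of the arguments of $\Psi$ in (9). By concavity,
$$\frac{\Psi(\bar u)}{\bar u}\ge\frac{h(p)}{2p}-o(1).$$

Put $u_*=4/(1+\log(1/p))^2$. The condition $p\le e/(1+e)$ says exactly that $b(1)\le2u_*^{-1/2}$. So the positive part in $\Psi(u_*)$ can be dropped, and
$$\frac{\Psi(u_*)}{u_*}=\frac12\Big(1+\log\frac1p-\int_0^1b(t)\,dt\Big)=\frac{h(p)}{2p}.$$
The function $\Psi(u)/u$ is strictly decreasing, so $\bar u\le u_*+o(1)$. Therefore $\xi\ge p/u_*=\frac p4(1+\log\frac1p)^2$. This completes the proof of Theorem 2. ∎
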